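# Instability of Minkowski space for the Einstein–Klein–Gordon system with a translation symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minkowski space is stable for the Einstein–Klein–Gordon system under asymptotically flat perturbations, and for the vacuum equations under translation-invariant perturbations. We prove that it is unstable when the massive field and the translation symmetry are combined. Every small solution with compactly supported fields and nonzero scalar field leaves a fixed scale-invariant neighbourhood of Minkowski space. For data of size $\varepsilon$ with a fixed profile, this happens at time $\exp((\tau_*+o(1))/\varepsilon^2)$, and we compute $\tau_*$. In contrast, we prove that small solutions of the Einstein–Klein–Gordon system of $2+1$ gravity are future geodesically complete and converge to a non-flat cone. No rotational symmetry or polarization is assumed.

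## 1. Introduction

### Known results

Stability of Minkowski space for the asymptotically flat $3+1$ Einstein–Klein–Gordon system is due to LeFloch–Ma [14], Q. Wang [19] and Ionescu–Pausader [12]. Huneau [11] proved stability for the vacuum equations with a translational Killing field and compactly supported wave data.

Ma [15] asked what happens when a massive scalar field is added to Huneau's setting, and studied two-dimensional wave–Klein–Gordon models in preparation. Global existence is now known for several such models [7, 8, 15, 16, 18]. They omit the feedback in which $\phi^2$ sources a wave whose undifferentiated value changes the mass of $\phi$.

For the Einstein system itself, Chen–Zhou [3] obtained global regularity assuming polarization and an additional rotational symmetry. To my knowledge, the stability question was open both for this system and for the asymptotically flat $2+1$ Einstein–Klein–Gordon system.

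### Setting

Fix $m>0$ and $\alpha\in\{0,1\}$. For a $2+1$ dimensional metric $g$ and real functions $\gamma,\omega,\phi$, consider

$$
\begin{aligned}
\mathrm{Ric}_g&=2\,d\gamma^2+\tfrac12e^{-4\gamma}d\omega^2+d\phi^2+m^2e^{-2\alpha\gamma}\phi^2g,\\
\Box_g\gamma&=-\tfrac12e^{-4\gamma}g(d\omega,d\omega)-\tfrac\alpha2m^2e^{-2\alpha\gamma}\phi^2,\\
\Box_g\omega&=4g(d\gamma,d\omega),\qquad \Box_g\phi=m^2e^{-2\alpha\gamma}\phi .
\end{aligned}\tag{1.1}
$$

For $\alpha=1$ this is the standard Kaluza–Klein reduction [4] of the $3+1$ system

$$\mathrm{Ric}_{\mathbf g}=d\phi^2+\tfrac12m^2\phi^2\mathbf g,\qquad \Box_{\mathbf g}\phi=m^2\phi$$

with Killing field $Z=\partial_{x^3}$. Here $\mathbf g=e^{-2\gamma}g+e^{2\gamma}(dx^3+A)^2$ and $dA=e^{-4\gamma}*d\omega$.

For $\alpha=0$ it is the $2+1$ Einstein–Klein–Gordon system, coupled to a wave map $(\gamma,\omega)$ which may be taken to be zero.

Let $\eta$ be the Minkowski metric and $(r,\vartheta)$ polar coordinates. For a small Killing field $\xi$ of $\eta$, put

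$$g_\xi=\eta_{\mu\nu}(dx^\mu+\xi^\mu d\vartheta)(dx^\nu+\xi^\nu d\vartheta).$$

This flat metric is the pullback of $\eta$ by the multivalued map $\Phi(x)=\exp(\vartheta(x)\xi)x$. It plays the role of the Schwarzschild exterior, and $\xi$ encodes the deficit angle and the momenta.

**Definition.** *$\varepsilon$-data* are smooth solutions of the constraint equations on $\{t=1/2\}$ such that:

- on $r\le1$ they are within $\varepsilon$ of the trivial data in $C^{20}$;
- on $r\ge1/4$ they are the data of $(g_\xi,0,0,0)$, with $|\xi|\le\varepsilon$.

Since $m$ is arbitrary, the radius $1/4$ is only a normalization. Lemma 2.1 constructs such data with arbitrary field profiles.

The maximal development [5] contains a surface $\Sigma$ close to the unit hyperboloid $\mathbb H^2$ and parametrized by it (Lemma 2.2). Let $s-1$ be proper time along the future geodesics of $e^{-2\alpha\gamma}g$ normal to $\Sigma$, and label these geodesics by $y\in\Sigma$. In Minkowski space, $s=\sqrt{t^2-r^2}$.

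Statements involving $s$ refer to the maximal slab on which this foliation is regular (Section 3). For $\alpha=1$, $s-1$ is there the Lorentzian distance in $\mathbf g$ from $\Sigma\times\mathbb R$, and we measure tensors with the Riemannian metric $\mathbf g+2ds^2$.

### Results

**Theorem A (instability).** *Let $\alpha=1$. There are $\varepsilon_0,c_0>0$, depending only on $m$, such that the following holds for all $\varepsilon$-data with $\varepsilon\le\varepsilon_0$.*

1. *If $\phi\equiv0$, the foliation is regular for all $s\ge1$ and $s^2|\mathrm{Riem}_{\mathbf g}|\lesssim\varepsilon s^{-1/25}$.*
2. *If $\phi\not\equiv0$, there is a point where $s^2|\mathrm{Riem}_{\mathbf g}|\ge c_0$.*

Part 1 is a form of Huneau's theorem, included for comparison. In part 2, $c_0$ does not depend on how small the data are.

**Theorem B (sharp time).** *Let $\alpha=1$. Consider a family of $O(\varepsilon)$-data in which $\phi$ and its normal derivative equal $\varepsilon\phi_0$ and $\varepsilon\phi_1$, with $(\phi_0,\phi_1)\ne0$ fixed. Write $\langle k\rangle=\sqrt{m^2+|k|^2}$ and $\hat f(k)=\int e^{-ik\cdot x}f\,dx$. For $y=(\langle k\rangle,k)/m\in\mathbb H^2$, set*

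$$\varrho(y)=\frac{m^2}{8\pi^2}\big|\langle k\rangle\hat\phi_0(k)+i\hat\phi_1(k)\big|^2,\qquad \tau_*=\frac2{\max\varrho}.$$

*Let $S_\varepsilon$ be the infimum of $s$ over the points where $s^2|\mathrm{Riem}_{\mathbf g}|\ge c_0$. Then*

$$\lim_{\varepsilon\to0}\varepsilon^2\log S_\varepsilon=\tau_* .$$

*For each $\ell<\tau_*$, uniformly in $y$ and in $\log s\le\ell/\varepsilon^2$, the energy density satisfies*

$$s^2\,\mathbf T(\partial_s,\partial_s)=\varepsilon^2\left(\frac{\varrho(y)}{1-\frac12\varepsilon^2\varrho(y)\log s}+o(1)+O(s^{-1/2})\right).\tag{1.2}$$

*Moreover, $\varepsilon^{-1}\sup s|\phi|\to\infty$ as $\varepsilon\to0$.*

So the linear decay estimate $|\phi|\le C\varepsilon/s$ is false for this system.

**Theorem C (stability in $2+1$ gravity).** *Let $\alpha=0$ and let $\varepsilon$ be small. The maximal development of $\varepsilon$-data is future causally geodesically complete. To the future of $\Sigma$, $g=-ds^2+s^2h(s)$ for all $s\ge1$, and*

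$$s^2|\mathrm{Riem}_g|\lesssim\varepsilon^2,\qquad |\gamma|+|\omega|\lesssim\varepsilon s^{-1/50},\qquad ms\,\phi=\mathrm{Re}\big(e^{-ims}a_\infty(y)\big)+O(\varepsilon s^{-1/25}),$$

*with $|a_\infty|\lesssim\varepsilon$. The metrics $h(s)$ converge in $C^2$ to a metric $h_\infty$ of Gauss curvature $-1+\frac12|a_\infty|^2$. The limiting cone $-ds^2+s^2h_\infty$ is flat only if $\phi\equiv0$.*

Theorems A and B do not assert that a singularity forms. The threshold $c_0S_\varepsilon^{-2}$ is tiny in absolute terms, and geodesic completeness for $\alpha=1$ is not decided here.

### Method

Translation-invariant matter has a logarithmic Newtonian potential, which eventually slows any expansion. In $2+1$ gravity there is no Newtonian force. Both facts appear in an averaged Raychaudhuri equation, whose matter term is proportional to $\alpha^2$. We justify the averaging under the sole assumption that the solution stays in a fixed $L^\infty$ neighbourhood of Minkowski space. All norms are taken in the evolving metric, which moves far from its initial value.

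Reducing Klein–Gordon equations to ODEs along rays goes back to Klainerman [13]. Hyperbolic expansion was used for the reduced vacuum equations by Choquet-Bruhat–Moncrief [6], and Gaussian coordinates for the open $3+1$ Milne model by Wang–Yuan [20]. The lower bound in Theorem B adapts the Beale–Kato–Majda argument [1]. The law (1.2) is that of the Newtonian aggregation equation [2].

## 2. The data and the initial hyperboloid

**Lemma 2.1.** *Prescribe smooth values and normal derivatives of $(\gamma,\omega,\phi)$ supported in $r<1/8$, and multiply them by $\varepsilon$. For small $\varepsilon$, they are the field components of $O(\varepsilon)$-data.*

*Proof.* On $[-1,1]^2$, take the metric $dx_1^2+f^2dx_2^2$ and a second fundamental form with orthonormal components $\mathrm{II}_{11}=0$, $\mathrm{II}_{12}=p$, $\mathrm{II}_{22}=q$. With $'=\partial_1$ and $\nu$ the unit normal, the constraints read

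$$f''=-f(p^2+T_{\nu\nu}),\qquad p'+2f'p/f=T_{\nu2},\qquad q'+f'q/f=\partial_2p/f-T_{\nu1}.$$

The stress-energy components depend only on $f$ and the prescribed fields. Solve the first two ODEs, then the third, with trivial data at $x_1=-1$. The resulting geometry is $O(\varepsilon^2)$-close to trivial in every $C^j$.

On the annulus $1/8<r<1/4$, the constraints are the Gauss–Codazzi equations of Minkowski space. So the universal cover of the annulus has an immersion $\iota$ into $\mathbb R^{2+1}$ inducing the data, with holonomy $\exp(2\pi\xi)$ and $|\xi|\lesssim\varepsilon^2$. The map $\Phi^{-1}\circ\iota$ descends to an embedding into $(\mathbb R^{2+1},g_\xi)$ that is $O(\varepsilon^2)$-close to the standard inclusion in $\{t=1/2\}$. Interpolate between these two embeddings and take the induced data. ∎

**Lemma 2.2.** *For small $\varepsilon$, the development of $\varepsilon$-data contains a complete spacelike surface $\Sigma\cong\mathbb R^2$ with the following properties.*

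1. *On each compact set, $\Sigma$ is $O(\varepsilon)$-close to $\mathbb H^2$ in $C^{10}$. The fields have compact support on $\Sigma$ and are $O(\varepsilon)$ there with ten derivatives.*
2. *Its shape operator $S$ satisfies $\nabla^j(S-I)\in L^2\cap L^\infty$ for all $j$, and $\|S-I\|_{H^6}\lesssim\varepsilon$.*
3. *Every future causal geodesic from $\{t=1/2\}$ that does not reach $\Sigma$ is future complete.*

*Proof.* Use the wave gauge relative to a background equal to $\eta$ near $r=0$ and to $g_\xi$ for $r\ge1/8$. Cauchy stability gives an $O(\varepsilon)$ solution for $t\le10$. By uniqueness it equals $(g_\xi,0,0,0)$ for $r\ge t-1/5$. We extend it by that formula to all of $\{r\ge t-1/5\}$.

Take $\Sigma=\mathbb H^2$ for $r\le3$. To construct the end, write $\exp(\vartheta\xi)x=\Lambda_\vartheta x+c_\vartheta$. For $x\in\mathbb H^2$ with $r\ge3$, put

$$n=\Lambda_\vartheta x,\qquad f=1-\eta(c_\vartheta,n).$$

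Regard $f$ locally as a function of $n\in\mathbb H^2$, and set $p=fn-\nabla f$. The map $p$ is equivariant under the holonomy. It satisfies $dp=(f-\nabla^2f)\,dn$, so its unit normal is $n$.

Lorentz transformations act smoothly on the closed Klein disc, with coordinates $w^i=n^i/n^0$. Hence, on a fundamental domain, $f=1+n^0F(w)$, where $F$ and all its derivatives are $O(\varepsilon)$. Since $\nabla^2n^\mu=n^\mu h_{\mathbb H^2}$,

$$f-\nabla^2f=I-E,\qquad E=n^0\,\partial_i\partial_jF\,dw^i dw^j .$$

Also $|dw^i|\le1/n^0$ and $\nabla^2w^i=-2\,dw^i\odot d\log n^0$. Therefore $|\nabla^jE|\lesssim_j\varepsilon/n^0$, and $1/n^0\in L^2(\mathbb H^2)$. The surface $p$ has metric $(I-E)^2$ and shape operator $(I-E)^{-1}$.

Replacing $F$ by its tangent affine function shows that $p-n=O(\varepsilon)$ in the Euclidean norm. So $\Phi^{-1}\circ p=x+O(\varepsilon)$ is single-valued and lies in $\{r>t-1/5\}$. Join it to $\mathbb H^2$ over $3\le r\le4$. The result is a properly immersed spacelike plane, hence a graph, and it satisfies 1 and 2.

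The region between $\{t=1/2\}$ and $\Sigma$ is a development of the data. A causal geodesic that stays in it eventually lies in the flat part, where the Christoffel symbols are $O(\varepsilon/t)$. There $\dot t\lesssim t^{C\varepsilon}$, which gives 3. ∎

## 3. The equations

Put $\tau=\log s$ and $N=e^{\alpha\gamma}$. In our foliation,

$$g=s^2(-N^2d\tau^2+h).$$

From now on $\nabla$, $\Delta$, norms and integrals refer to $h=h(\tau)$, and $K$ is its Gauss curvature. Define

$$B=\tfrac12h^{-1}h_\tau,\qquad b=\operatorname{tr}B,\qquad\theta=b-\alpha\gamma_\tau,\qquad u=ms\phi,\qquad v=\phi_\tau+\phi.$$

The shape operator of a slice is $(sN)^{-1}(I+B)$. Collect the unknowns as

$$G=(\gamma,\omega,\gamma_\tau,\omega_\tau,\nabla\gamma,\nabla\omega,B),\qquad\Psi=(u,v,\nabla\phi),\qquad W=(G,\Psi).$$

Lemma 2.2 gives $\|W(0)\|_{H^6}\lesssim\varepsilon$.

The foliation is *regular* on $[0,\bar\tau]$ if it embeds $[0,\bar\tau]\times\Sigma$ in the maximal development and each $\nabla^jW$ is bounded there in $L^2\cap L^\infty$. The slices are then complete, and the fields have compact support on them.

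The operator $\mathcal L=-s^2N^2\Box_g$ is

$$\mathcal Lf=f_{\tau\tau}+(1+\theta)f_\tau-N\operatorname{div}(N\nabla f).$$

The field equations become

$$
\begin{aligned}
\mathcal L\phi&=-m^2s^2\phi,\\
\mathcal L\gamma&=\tfrac\alpha2u^2+\tfrac12e^{-4\gamma}(N^2|\nabla\omega|^2-\omega_\tau^2),\\
\mathcal L\omega&=4(\gamma_\tau\omega_\tau-N^2\nabla\gamma\cdot\nabla\omega).
\end{aligned}\tag{3.1}
$$

The lapse was chosen so that the frequency $ms$ does not depend on $y$.

Write $R=\mathrm{Ric}_g$. Then $R_{\tau\tau}=2\gamma_\tau^2+\frac12e^{-4\gamma}\omega_\tau^2+\phi_\tau^2-u^2$. The trace-free spatial part $\hat R$ is quadratic in $\nabla\gamma,\nabla\omega,\nabla\phi$. In three dimensions Ricci determines the full curvature, so the Riccati, Codazzi and Gauss equations are

$$B_\tau+B+B^2-\alpha\gamma_\tau(I+B)=N\nabla^2N-\tfrac12R_{\tau\tau}I+N^2\hat R,\tag{3.2}$$

$$\operatorname{div}B-\nabla b=-\alpha\nabla\gamma+\alpha(B-bI)\nabla\gamma+R(\partial_\tau,\cdot),\tag{3.3}$$

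$$K=-N^{-2}\det(I+B)+s^2T_{\nu\nu}.\tag{3.4}$$

Here $2s^2T_{\nu\nu}=N^{-2}(R_{\tau\tau}+2u^2)+2|\nabla\gamma|^2+\frac12e^{-4\gamma}|\nabla\omega|^2+|\nabla\phi|^2$.

Take the trace of (3.2) and use $N\Delta N=\alpha(\gamma_{\tau\tau}+(1+\theta)\gamma_\tau-\mathcal L\gamma)$. This gives the Raychaudhuri equation

$$\theta_\tau+\theta-2\alpha\gamma_\tau+\Pi=(1-\tfrac{\alpha^2}2)u^2-\phi_\tau^2,\tag{3.5}$$

where

$$\Pi=|B-\alpha\gamma_\tau I|^2+(2-\alpha^2)\gamma_\tau^2+\tfrac12e^{-4\gamma}\big((1-\alpha)\omega_\tau^2+\alpha N^2|\nabla\omega|^2\big)\ge0 .$$

Let $Q$ denote any sum of terms quadratic in $G$ or quadratic in $\Psi$, with coefficients smooth in $\gamma$ and $1/s$. Then

$$
\begin{gathered}
\theta_\tau+\theta=2\alpha\gamma_\tau+Q,\qquad B_\tau+B=\alpha\gamma_\tau I+\alpha N^2\nabla^2\gamma+Q,\\
\operatorname{div}B-\nabla b=-\alpha\nabla\gamma+Q.
\end{gathered}\tag{3.6}
$$

For $\alpha=1$, the Kaluza–Klein formulas express $\mathrm{Riem}_{\mathbf g}$ through $\mathrm{Ric}_g$, the Hessians of $\gamma$ and $\omega$, and terms quadratic in $d\gamma,d\omega$. Eliminating $\gamma_{\tau\tau}$ and $\omega_{\tau\tau}$ by (3.1) gives, for small $|W|$,

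$$s^2|\mathrm{Riem}_{\mathbf g}|\lesssim|W|+|\nabla W|.\tag{3.7}$$

## 4. Estimates in a fixed neighbourhood

Fix a small $\delta=\delta(m)>0$, and then take $\varepsilon$ small depending on $\delta$. Define the exit time

$$T=\sup\{\bar\tau:\text{ the foliation is regular and }\|W\|_\infty<\delta\text{ on }[0,\bar\tau]\}.$$

By (3.4), $-2\le K\le-\frac12$ for $\tau<T$. Each slice is therefore a Cartan–Hadamard surface, and the following hold for tensors with uniform constants:

$$\|f\|_2^2\le8\|\nabla f\|_2^2,\qquad\|f\|_\infty\lesssim\|f\|_{H^2},\qquad\|f\|_\infty^2\lesssim\|f\|_2\|\nabla f\|_\infty,\tag{4.1}$$

$$\|\nabla^if_1\otimes\nabla^jf_2\|_2\lesssim\|f_1\|_\infty\|f_2\|_{H^{i+j}}+\|f_2\|_\infty\|f_1\|_{H^{i+j}}.\tag{4.2}$$

The first is McKean's inequality [17]. The next two follow from Rauch comparison. All three pass to tensors by Kato's inequality. Inequality (4.2) follows from the interpolation inequality

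$$\|\nabla^jf\|_{2n/j}\lesssim\|f\|_\infty^{1-j/n}\|\nabla^nf\|_2^{j/n},$$

whose proof by integration by parts gives a constant independent of the metric [10, §12].

Write $G_n=\|G\|_{H^n}$ and $\Psi_n=\|\Psi\|_{H^n}$. These inequalities give

$$\|Q\|_{H^n}\lesssim q_n:=\delta G_n+\|\Psi\|_\infty\Psi_n,\qquad\|K+1\|_{H^n}\lesssim G_n+q_n .$$

**Proposition 4.1.** *We have $T>0$. On $[0,T)$,*

$$\|W\|_{H^6}\lesssim\varepsilon s^{1/100},\tag{4.3}$$

$$G_n(\tau)\lesssim\varepsilon s^{-1/25}+\sup_{[0,\tau]}\|\Psi\|_\infty\Psi_n\qquad(1\le n\le6).\tag{4.4}$$

*If $T<\infty$, the foliation is regular beyond $T$ and $\|W(T)\|_\infty=\delta$.*

*Proof.* **Step 1: the fields.** For $f=\gamma$ or $\omega$, put $\lambda=1/16$ and $V=-\lambda(1-\lambda)$. For $f=\phi$, put $\lambda=1$ and $V=m^2s^2$. With $z=f_\tau+\lambda f$, the equations (3.1) read

$$f_\tau=z-\lambda f,\qquad z_\tau=-(1-\lambda)z+N^2\Delta f-Vf+F.$$

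Here $F=Q$ for $\gamma,\omega$, and $F=-\theta\phi_\tau+\alpha N^2\nabla\gamma\cdot\nabla\phi$ for $\phi$. Define

$$E_j[f]^2=\int|\nabla^jz|^2+N^2|\nabla^{j+1}f|^2+V|\nabla^jf|^2 .$$

By (4.1), $\sum_{j\le n}E_j[f]$ is comparable to $\|(f,f_\tau,\nabla f)\|_{H^n}$ for $f=\gamma,\omega$. For $f=\phi$ it is comparable to $\Psi_n$.

After integration by parts, the principal part of $(E_j^2)_\tau$ is

$$\int-2(1-\lambda)|\nabla^jz|^2-2\lambda N^2|\nabla^{j+1}f|^2+(V_\tau-2\lambda V)|\nabla^jf|^2 .$$

This is at most $-E_j^2/8$ for $\gamma,\omega$, and at most $0$ for $\phi$. Derivatives of $N$ and $h$ in this computation contribute $O(\delta E_j^2)$. The remaining terms come from $\nabla^jF$ and the commutators

$$[\partial_\tau,\nabla^j]U=\sum_{1\le i\le j}\nabla^iB*\nabla^{j-i}U\qquad(U=z,\ \nabla f,\ f),$$

$$\nabla^j(N^2\Delta f)-N^2\Delta\nabla^jf=\sum_{i<j}\nabla^i(\nabla N^2)*\nabla^{j-i}\nabla f+N^2\sum_{i<j}\nabla^iK*\nabla^{j-1-i}\nabla f .$$

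The commutator with $U=\phi$ carries the weight $ms$, so it is estimated through $u$. Write $K=-1+(K+1)$ and apply (4.2). We obtain

$$
\begin{aligned}
E_j[f]_\tau&\le-\tfrac1{16}E_j[f]+C_j\Big(\sum_{i<j}E_i[f]+q_j\Big)\qquad(f=\gamma,\omega),\\
E_j[\phi]_\tau&\le C_j\Big(\sum_{i<j}E_i[\phi]+\delta(G_j+\Psi_j)\Big).
\end{aligned}
$$

For $j=0$ there are no commutators. Put $E_U=E_0[\gamma]+E_0[\omega]$, and let $\tilde\phi$ be any spatially compactly supported solution of $\mathcal L\tilde\phi=-m^2s^2\tilde\phi$. Then (3.1) gives

$$(E_U)_\tau\le-\tfrac1{20}E_U+C\alpha\|u^2\|_2,\qquad E_0[\tilde\phi]_\tau\le C\delta E_0[\tilde\phi].\tag{4.5}$$

**Step 2: the geometry.** By (3.6),

$$
\begin{aligned}
\partial_\tau\|\theta\|_{H^n}&\le-\|\theta\|_{H^n}+C_n(\|\gamma_\tau\|_{H^n}+q_n),\\
\partial_\tau\|B\|_2&\le-\|B\|_2+C(E_0[\gamma]+E_1[\gamma]+q_0).
\end{aligned}
$$

For higher derivatives of $B$ we use the constraint, which loses no derivative. For a tensor $U$ with one distinguished index, integration by parts gives

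$$\|\nabla U\|_2^2\le\|\operatorname{div}U\|_2^2+\|\operatorname{curl}U\|_2^2+C\|U\|_2^2 .$$

In two dimensions, $\operatorname{curl}B$ is a rotation of $\operatorname{div}B-\nabla b$. Take $U=\nabla^{j-1}B$, commute derivatives, and use (3.6):

$$\|\nabla^jB\|_2\lesssim\|\nabla^jb\|_2+G_{j-1}+\|\Psi\|_\infty\Psi_{j-1}.\tag{4.6}$$

**Step 3: combination.** For $n\ge1$ and a small $\beta=\beta(n)>0$, set

$$\mathcal G_n=\sum_{j\le n}\beta^j(E_j[\gamma]+E_j[\omega])+\beta^{n+1}(\|\theta\|_{H^n}+\|B\|_2),\qquad\mathcal M_n=\sum_{j\le n}\beta^jE_j[\phi].$$

Since $b=\theta+\alpha\gamma_\tau$, induction in (4.6) gives $\mathcal G_n\lesssim G_n\lesssim\mathcal G_n+\|\Psi\|_\infty\Psi_n$. The lower-order linear terms in Steps 1 and 2 gain a factor $\beta$. Hence

$$
\begin{aligned}
(\mathcal G_n)_\tau&\le-\tfrac1{20}\mathcal G_n+C_n(\delta\mathcal G_n+\|\Psi\|_\infty\Psi_n),\\
(\mathcal M_n)_\tau&\le\tfrac1{200}\mathcal M_n+C_n\delta(\mathcal G_n+\mathcal M_n).
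\end{aligned}
$$

Choosing $\delta$ small in terms of $C_1,\dots,C_6$ proves (4.3) and (4.4). For every $n$, the same inequalities bound $\|W\|_{H^n}$ on bounded subsets of $[0,T)$.

**Step 4: continuation.** On bounded time intervals, the data on the slices are now uniformly bounded in every $C^j$, in normal coordinates on unit balls. Local existence in wave coordinates [4] gives local solutions for a uniform time. These can be put in our Gaussian coordinates for a uniform time, and they agree on overlaps by geometric uniqueness. The resulting slab is globally hyperbolic, so it lies in the maximal development.

Outside a compact set the fields vanish and $B_\tau+B+B^2=0$. This ODE preserves square integrability of $B$ and its derivatives. So regularity extends for a uniform time. This proves $T>0$ and the last assertion. ∎

## 5. Averaging

By (3.1),

$$u_\tau=msv,\qquad v_\tau=-msu-\theta v+\mathcal E,\qquad\mathcal E=\frac{\theta u+N\operatorname{div}(N\nabla u)}{ms}.$$

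Since also $\nabla\phi=\nabla u/(ms)$, the bound (4.3) gives

$$\|\mathcal E\|_{H^4}+\|\nabla\phi\|_{H^5}\lesssim\varepsilon s^{-99/100}.\tag{5.1}$$

Define

$$a=e^{ims}(u+iv),\qquad\rho=\tfrac12|a|^2,\qquad X(\tau,y)=\int_0^\tau\theta\,d\tau' .$$

For small $\delta$ we have $e^{|X|}\le s^{1/100}$. Direct computation gives

$$a_\tau=-\tfrac12\theta(a-e^{2ims}\bar a)+ie^{ims}\mathcal E,\tag{5.2}$$

$$\Big(\frac{uv}{ms}\Big)_\tau=v^2-u^2+O(\varepsilon^2s^{-1/2})\quad\text{in }L^2\cap L^\infty.\tag{5.3}$$

**Lemma 5.1.** *There is a function $a_*(y)$ with $\|a_*\|_{L^2(h(0))\cap L^\infty}\lesssim\varepsilon$ such that, on $[0,T)$,*

$$\|a-e^{-X/2}a_*\|_{L^2\cap L^\infty}\lesssim\varepsilon s^{-3/4}.\tag{5.4}$$

*With $\rho_*=\frac12|a_*|^2$, it follows that*

$$\|\rho-e^{-X}\rho_*\|_{L^2\cap L^\infty}\lesssim\varepsilon^2s^{-1/2},\qquad\|a\|_2+E_U\lesssim\varepsilon.\tag{5.5}$$

*If $T=\infty$ and $\phi\not\equiv0$, then $a_*\not\equiv0$.*

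*Proof.* Put $\tilde a=a-\theta e^{2ims}\bar a/(4ims)$. This correction cancels the oscillatory term in (5.2). Since $|\theta|+|\theta_\tau|\lesssim\delta$ by (3.6),

$$|\tilde a_\tau+\tfrac12\theta\tilde a|\lesssim|\mathcal E|+|a|/s .$$

The right side is $O(\varepsilon s^{-99/100})$ in $L^2\cap L^\infty$. The area form of $h(\tau)$ is $e^{X+\alpha(\gamma-\gamma(0))}$ times that of $h(0)$, so $\|e^{X/2}f\|_{L^2(h(0))}\approx\|f\|_2$.

Thus $(e^{X/2}\tilde a)_\tau=O(\varepsilon s^{-98/100})$ in $L^2(h(0))\cap L^\infty$. Let $a_*$ be the limit of $e^{X/2}\tilde a$ as $\tau\to T$. This gives (5.4) and the bounds on $\rho$ and $\|a\|_2$. The bound on $E_U$ follows from (4.5).

For the last assertion, use the conserved symplectic form of the linear equation $\Box_g\tilde\phi=m^2e^{-2\alpha\gamma}\tilde\phi$. On our slices it is

$$\Omega(\phi,\tilde\phi)=\frac1m\int N^{-1}(u\tilde v-\tilde uv).$$

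If $\phi\not\equiv0$, choose $\tilde\phi$ with Cauchy data supported in $r\le1/4$ and $\Omega\ne0$. If $T=\infty$ and $a_*\equiv0$, then (5.4) and (4.5) give $|\Omega|\lesssim s^{-3/4+C\delta}\to0$, a contradiction. ∎

**Lemma 5.2.** *Let $\alpha=1$ and $Y=-\frac12\int_0^\tau\rho_*e^{-X}d\tau'$. On $[0,T)$,*

$$X+\theta-2\gamma+\int_0^\tau\Pi\,d\tau'=Y+O(\varepsilon),\tag{5.6}$$

$$(e^Y)_\tau=-\tfrac12\rho_*e^{Y-X}\le-\tfrac14\rho_* .\tag{5.7}$$

*Proof.* The right side of (3.5) is

$$-\tfrac12\rho+\tfrac34(u^2-v^2)+O(\varepsilon^2s^{-1/2}).$$

Integrate in $\tau$, using (5.3) and (5.5). This gives (5.6). Since $\Pi\ge0$, it follows that $X\le Y+C\delta$, which gives (5.7). ∎

## 6. Proof of Theorem A

If $\phi\equiv0$, then (4.4) gives $\|W\|_{H^6}\lesssim\varepsilon s^{-1/25}$. So $T=\infty$, and (3.7) proves part 1.

Let $\phi\not\equiv0$. If $T=\infty$, Lemma 5.1 gives a point $y$ with $\rho_*(y)>0$. Then (5.7) gives $0<e^Y\le1-\rho_*(y)\tau/4$ for all $\tau$, which is impossible. Hence

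$$T<\infty,\qquad\|W(T)\|_\infty=\delta .$$

It remains to show that the curvature detects this exit. Let $\mu$ be the supremum of $s^2|\mathrm{Riem}_{\mathbf g}|$ over $0\le\tau\le T$. We may assume $\mu\le1$.

*The matter.* The Einstein equation gives

$$\tfrac12(\phi_\tau^2+u^2+N^2|\nabla\phi|^2)=s^2\mathbf T(\partial_s,\partial_s)\lesssim\mu .\tag{6.1}$$

So $|\Psi|\lesssim\mu^{1/2}$.

*The wave map.* Let $\mathbf D$ be the connection of $\mathbf g$. Since $dZ^\flat=2\,d\gamma\wedge Z^\flat+e^{2\gamma}dA$,

$$s|\mathbf DZ|\approx|\gamma_\tau|+|\omega_\tau|+|\nabla\gamma|+|\nabla\omega| .$$

Killing's identity gives $|\mathbf D^2Z|\lesssim|\mathrm{Riem}_{\mathbf g}|$, and $|W|\le\delta$ gives $|\mathbf D\partial_s|\lesssim1/s$. Therefore $s|\mathbf DZ|$ has bounded Lipschitz constant on $(\Sigma,h)$. Its $L^2$ norm is $O(\varepsilon)$ by (5.5). The last inequality in (4.1) now gives $s|\mathbf DZ|\lesssim\varepsilon^{1/2}$. In the same way, $|\gamma|+|\omega|\lesssim\varepsilon^{1/2}$.

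*The shape operator.* In the quotient metric $\bar g=e^{-2\gamma}g$ the foliation is Gaussian. Its shape operator is $(I+\bar B)/s$, where $\bar B=B-\gamma_\tau I$. So

$$\bar B_\tau+\bar B+\bar B^2=-s^2\,\mathrm{Riem}_{\bar g}(\cdot,\partial_s)\partial_s .$$

By O'Neill's submersion formula, $|\mathrm{Riem}_{\bar g}|\lesssim|\mathrm{Riem}_{\mathbf g}|+|\mathbf DZ|^2$. The right side is thus $O(\mu+\varepsilon)$. Since $|\bar B|\lesssim\delta$, the damping gives $|\bar B|\lesssim\mu+\varepsilon$.

Altogether, $\delta\lesssim\mu^{1/2}+\varepsilon^{1/2}$. For small $\varepsilon_0$ this gives $\mu\ge2c_0$, with $c_0=c_0(m)>0$. ∎

## 7. Proof of Theorem B

We need a logarithmic estimate for the Codazzi equation.

**Lemma 7.1.** *Let $(\Sigma,h)$ be complete and simply connected, with $-2\le K\le-\frac12$. Let $B$ be a symmetric tensor with trace $b$ and $\operatorname{div}B-\nabla b=J$. For $\Xi\ge2$,*

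$$\|B\|_\infty\lesssim\|B\|_2+(\|b\|_\infty+\|J\|_2)\log\Xi+\Xi^{-1}(\|\nabla b\|_\infty+\|J\|_\infty).$$

*Proof.* The Ahlfors–Yau Schwarz lemma [21] states the following for conformal metrics $h_1,h_2$. If $h_1$ is complete with curvature at least $-A_1\le0$, and $h_2$ has curvature at most $-A_2<0$, then $h_2\le(A_1/A_2)h_1$. So $\Sigma$ is conformally the disc, and $h$ is within a factor 2 of the Poincaré metric.

Center the disc at the given point and write $h=e^{2\psi}|d\zeta|^2$. The curvature equation for $\psi$ and interior elliptic estimates give $|\psi|+|d\psi|\lesssim1$ on $|\zeta|\le\frac12$.

Let $\hat B_{ij}$ be the coordinate components of the trace-free part of $B$, and put $w=\hat B_{11}-i\hat B_{12}$. The equation becomes

$$2\bar\partial w=e^{2\psi}(\partial b+J_1-iJ_2).$$

Let $\chi$ be a cutoff supported in $|\zeta|<\frac12$ and equal to 1 on $|\zeta|\le\frac14$. Then $w(0)=-\pi^{-1}\int\bar\partial(\chi w)/\zeta$. The term with $\bar\partial\chi$ is $O(\|B\|_2)$.

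In the other term, write $\chi(\zeta)=\chi(\Xi\zeta)+(\chi(\zeta)-\chi(\Xi\zeta))$. The inner piece is $O(\Xi^{-1}(\|\nabla b\|_\infty+\|J\|_\infty))$. In the outer piece, apply Cauchy–Schwarz to $J$ and integrate $\partial b$ by parts. This gives $O((\|J\|_2+\|b\|_\infty)\log\Xi)$. ∎

### Step 1: the profile

By (4.3) and Proposition 4.1, $T\to\infty$ as $\varepsilon\to0$. On a fixed $\tau$-interval, $\phi$ is supported in a fixed compact set. There $g$ converges to the Minkowski metric and $\phi/\varepsilon$ is bounded in $C^3$. So $\phi/\varepsilon$ converges in $C^1$ to the free Klein–Gordon solution

$$\phi_L=\mathrm{Re}\,(2\pi)^{-2}\int e^{i(k\cdot x-(t-1/2)\langle k\rangle)}\big(\hat\phi_0+i\hat\phi_1/\langle k\rangle\big)\,dk .$$

The Hessian of $\langle k\rangle$ has determinant $m^2\langle k\rangle^{-4}$. By stationary phase, $ms\phi_L(sy)$ oscillates with limiting amplitude $\sqrt{2\varrho(y)}$. Divide (5.4) by $\varepsilon$, let $\varepsilon\to0$, and then let $s\to\infty$. We get

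$$\rho_*=\varepsilon^2(\varrho+o(1))\quad\text{uniformly in }y.\tag{7.1}$$

### Step 2: the density

Fix $0<\ell<\tau_*$ and put

$$\Xi(\tau)=2+\varepsilon^{-1}\sup_{[0,\tau]}\|a\|_{H^3}.$$

Assume $\Xi\le\Lambda$ on $[0,\bar\tau]$, where $\bar\tau\le\min(T,\ell/\varepsilon^2)$. The constant $\Lambda$ is chosen below, and $\varepsilon$ is small depending on it. Implicit constants may depend on $\ell$ and the family of data. They depend on $\Lambda$ only in the notation $O_\Lambda$ and $o(1)$.

By (5.1), $\Psi_3\lesssim\varepsilon\Xi$. So (4.4) gives $G_3\lesssim\varepsilon s^{-1/25}+\Lambda^2\varepsilon^2$. Hence $\theta$, $\gamma$ and $\int\Pi\,d\tau$ are $o(1)$, and (5.6) gives $X=Y+o(1)$. The equality in (5.7) and (7.1) then give

$$e^Y=1-\tfrac12\varepsilon^2\varrho\tau+o(1),\qquad e^X=1-\tfrac12\varepsilon^2\varrho\tau+o(1).\tag{7.2}$$

In particular, $e^X\ge\frac12(1-\ell/\tau_*)$. Now (5.4), (5.5) and (4.4) give

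$$\|\Psi\|_{L^2\cap L^\infty}\lesssim\varepsilon,\qquad G_3\lesssim\varepsilon s^{-1/25}+\varepsilon^2\Xi .\tag{7.3}$$

### Step 3: the Newtonian approximation

Put $\tau_0=100\log(1/\varepsilon)$. For $\tau\ge\tau_0$ we have $s^{-1/25}\le\varepsilon^4$, so $G_3\lesssim\varepsilon^2\Xi$.

Let $\sigma=\rho_*e^{-X}$. Then $\|\sigma\|_2\lesssim\varepsilon^2$ and $\sigma_\tau=-\theta\sigma$. By the Poincaré inequality in (4.1), there is a unique $\Gamma\in H^1$ with $-\Delta\Gamma=\sigma/2$, and $\|\Gamma\|_{H^1}\lesssim\varepsilon^2$. Differentiating the weak form of this equation gives

$$\|\Gamma_\tau\|_{H^1}\lesssim\varepsilon^2\|G\|_\infty=O_\Lambda(\varepsilon^4).$$

Put $f=\gamma-\Gamma$ and $p=\gamma_\tau+uv/(4ms)$. By (3.1), (5.3) and (5.5), for $\tau\ge\tau_0$,

$$\|f_\tau-p\|_{H^1}+\|p_\tau+p-\Delta f\|_2=O_\Lambda(\varepsilon^4).$$

Apply the zeroth-order wave energy estimate of Section 4, with $N=1$ and $z=p+f/16$. It gives

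$$\|p\|_2+\|f\|_{H^1}=O_\Lambda\big(\varepsilon^2e^{-(\tau-\tau_0)/20}+\varepsilon^4\big).$$

For $\tau\ge2\tau_0$ this is $O_\Lambda(\varepsilon^4)$. Since $\|\nabla\gamma_\tau\|_\infty=O_\Lambda(\varepsilon^2)$, (4.1) gives $\|\gamma_\tau\|_\infty=O_\Lambda(\varepsilon^3)$. Also

$$\|\Delta\gamma\|_2^2\le\|\nabla f\|_2\|\nabla\Delta\gamma\|_2+\|\sigma\|_2\|\Delta\gamma\|_2\le O_\Lambda(\varepsilon^6)+C\varepsilon^2\|\Delta\gamma\|_2 .$$

With Bochner's formula, we obtain bounds independent of $\Lambda$:

$$\|\gamma_\tau\|_{L^2\cap L^\infty}+\|\gamma\|_{H^2}\lesssim\varepsilon^2\qquad(\tau\ge2\tau_0).$$

By (7.3), $\|Q\|_{L^2\cap L^\infty}\lesssim\varepsilon^2$. The two damped equations in (3.6) therefore give

$$\|\theta\|_\infty+\|b\|_\infty+\|B\|_2\lesssim\varepsilon^2\qquad(\tau\ge3\tau_0).$$

Apply Lemma 7.1 with $J=-\nabla\gamma+Q$. We have $\|J\|_2\lesssim\varepsilon^2$ and $\|\nabla b\|_\infty+\|J\|_\infty\lesssim\varepsilon^2\Xi$. Hence

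$$\|B\|_\infty+\|\theta\|_\infty\lesssim\varepsilon^2\log\Xi\qquad(3\tau_0\le\tau\le\bar\tau).\tag{7.4}$$

### Step 4: the lower bound

Commute (5.2) with up to three derivatives and use (4.2):

$$\partial_\tau\|a\|_{H^3}\lesssim(\|B\|_\infty+\|\theta\|_\infty)\|a\|_{H^3}+\|a\|_\infty G_3+\|\mathcal E\|_{H^3}.$$

By (7.3), the integral of $G_3$ over $[0,\min(3\tau_0,\bar\tau)]$ is $o(1)$. So (5.1), (7.3) and (7.4) give

$$\Xi(\tau)\le C+C\varepsilon^2\int_0^\tau\Xi\log\Xi\,d\tau' .$$

Since $\varepsilon^2\tau\le\ell$, it follows that $\Xi\le\Lambda_0$, with $\Lambda_0$ independent of $\Lambda$. Choosing $\Lambda=2\Lambda_0$ closes the bootstrap.

Thus $\|W\|_{H^3}\lesssim\varepsilon$ on $[0,\min(T,\ell/\varepsilon^2)]$, and so $T>\ell/\varepsilon^2$. By (3.7), $\log S_\varepsilon\ge\ell/\varepsilon^2$.

Formula (1.2) follows from the identity in (6.1), together with (5.1), (5.5), (7.1) and (7.2). Near $\tau=\ell/\varepsilon^2$, equation (5.2) shows that $a$ changes by $o(\varepsilon)$ during one period of $e^{ims}$. So $|u|=ms|\phi|$ attains $|a|-o(\varepsilon)$. Letting $\ell\uparrow\tau_*$ in (1.2) shows that $\varepsilon^{-1}\sup s|\phi|\to\infty$.

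### Step 5: the upper bound

Let $y$ maximize $\varrho$. At $\tau=\ell/\varepsilon^2$, (7.2) gives $e^Y=1-\ell/\tau_*+o(1)$. Until time $T$, (5.7) and (7.1) give

$$(e^Y)_\tau\le-(1+o(1))\frac{\varepsilon^2}{2\tau_*}.$$

Since $e^Y>0$, we get $\varepsilon^2T\le\ell+2(\tau_*-\ell)+o(1)$. Section 6 shows that $\log S_\varepsilon\le T$. Letting $\ell\uparrow\tau_*$ completes the proof. ∎

## 8. Proof of Theorem C

Now $\alpha=0$, so $N=1$ and $\theta=b$. By (4.5), $E_U\lesssim\varepsilon s^{-1/20}$. Combining this with (4.3) and the last inequality in (4.1) gives

$$|(\gamma,\omega,\gamma_\tau,\omega_\tau,\nabla\gamma,\nabla\omega)|\lesssim\varepsilon s^{-1/50}.$$

With (5.1), equation (3.2) becomes

$$B_\tau+B+B^2=\tfrac12(u^2-v^2)I+O(\varepsilon^2s^{-1/25}).$$

The matter term is purely oscillatory. By (5.3), $\tilde B=B+\frac{uv}{2ms}I$ satisfies

$$|\tilde B_\tau+\tilde B|\lesssim\delta|\tilde B|+\varepsilon^2s^{-1/25}.$$

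Hence $|B|\lesssim\varepsilon s^{-1/25}$ and $X=O(\varepsilon)$. Then (5.4) gives $|a|\lesssim\varepsilon$. So $\|W\|_\infty\lesssim\varepsilon$, and Proposition 4.1 gives $T=\infty$. The curvature bound follows from (1.1).

*Asymptotics.* The function $X$ converges uniformly to a limit $X_\infty$, with error $O(\varepsilon s^{-1/25})$. So (5.4) gives the asymptotics of $\phi$, with $a_\infty=e^{-X_\infty/2}a_*$.

Interpolation along geodesics and (4.3) give

$$\|B\|_{C^2}\lesssim\|B\|_\infty^{1/2}\|B\|_{C^4}^{1/2}\lesssim\varepsilon s^{-3/200}.$$

Since $h_\tau=2hB$, the metrics $h$ converge in $C^2$. By (3.4), $K\to-1+\frac12|a_\infty|^2$. The limiting cone is flat exactly when this curvature is identically $-1$. By Lemma 5.1, that forces $\phi\equiv0$.

*Completeness.* Along a future causal geodesic in $\{s\ge1\}$,

$$\ddot s=-s\,h\big((I+B)\dot y,\dot y\big)\le0,\qquad|\dot y|_h\le\dot s/s .$$

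The metrics $h(\tau)$ are uniformly equivalent to the complete metric $h(0)$. So the geodesic and its velocity stay in a compact set on bounded parameter intervals, and it is future complete. Geodesics that never reach $\Sigma$ are future complete by Lemma 2.2.

The development we have constructed is therefore future causally geodesically complete, so it is the whole future part of the maximal development. ∎

For related stability results with massive fields on closed $3+1$ Milne models, see [9].

## References

1. J. T. Beale, T. Kato, A. Majda, *Remarks on the breakdown of smooth solutions for the 3-D Euler equations*, Comm. Math. Phys. 94 (1984).
2. A. Bertozzi, T. Laurent, F. Léger, *Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions*, Math. Models Methods Appl. Sci. 22 (2012).
3. H. Chen, Y. Zhou, *Global regularity for Einstein–Klein–Gordon system with $U(1)\times\mathbb R$ isometry group*, I (arXiv:1905.08964) and II.
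4. Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford University Press, 2009.
5. Y. Choquet-Bruhat, R. Geroch, *Global aspects of the Cauchy problem in general relativity*, Comm. Math. Phys. 14 (1969).
6. Y. Choquet-Bruhat, V. Moncrief, *Future global in time Einsteinian spacetimes with U(1) isometry group*, Ann. Henri Poincaré 2 (2001).
7. S. Dong, Z. Wyatt, *Two dimensional wave–Klein–Gordon equations with semilinear nonlinearities*, arXiv:2011.11990.
8. S. Duan, Y. Ma, *Global solutions of wave–Klein–Gordon system in two spatial dimensions with strong couplings in divergence form*, arXiv:2010.08951.
9. D. Fajman, Z. Wyatt, *Attractors of the Einstein–Klein–Gordon system*, arXiv:1901.10378; J. Wang, *Future stability of the 1+3 Milne model for Einstein–Klein–Gordon system*, arXiv:1805.01106.
10. R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17 (1982).
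11. C. Huneau, *Stability of Minkowski space-time with a translation space-like Killing field*, Ann. PDE 4 (2018), article 12.
12. A. Ionescu, B. Pausader, *The Einstein–Klein–Gordon Coupled System: Global Stability of the Minkowski Solution*, Ann. of Math. Studies 213, 2022.
13. S. Klainerman, *Global existence of small amplitude solutions to nonlinear Klein–Gordon equations in four space-time dimensions*, Comm. Pure Appl. Math. 38 (1985).
14. P. G. LeFloch, Y. Ma, *The global nonlinear stability of Minkowski space for self-gravitating massive fields*, arXiv:1511.03324.
15. Y. Ma, *Global solutions of nonlinear wave–Klein–Gordon system in two spatial dimensions: weak coupling case*, arXiv:1907.03516.
16. Y. Ma, *Global solutions of nonlinear wave–Klein–Gordon system in two spatial dimensions: a prototype of strong coupling case*, arXiv:2008.10023.
17. H. P. McKean, *An upper bound to the spectrum of $\Delta$ on a manifold of negative curvature*, J. Differential Geom. 4 (1970).
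18. A. Stingo, *Global existence of small amplitude solutions for a model quadratic quasi-linear coupled wave–Klein–Gordon system in two space dimension, with mildly decaying Cauchy data*, arXiv:1810.10235.
19. Q. Wang, *An intrinsic hyperboloid approach for Einstein Klein–Gordon equations*, arXiv:1607.01466.
20. J. Wang, W. Yuan, *Global stability of the open Milne spacetime*, arXiv:2307.04405.
21. S.-T. Yau, *A general Schwarz lemma for Kähler manifolds*, Amer. J. Math. 100 (1978).
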